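\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Sd}{\mathbb S^{d}}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\one}{\mathbf 1}
\newcommand{\Hs}{\mathrm H}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dist}{\operatorname{dist}}

\title{Randol's maximal theorem without convexity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\Omega\subset\R^{d+1}$ be a bounded set, and consider the maximal function
\[
\cM_\Omega(\omega)=\sup_{r>0}r^{(d+2)/2}|\widehat{\one_\Omega}(r\omega)|,\qquad \omega\in\Sd .
\]
Randol proved in 1969 that $\cM_\Omega\in L^p$ for some $p>2$ if $\Omega$ is convex and has analytic boundary. We remove the convexity assumption in every dimension. We also prove that $\cM_\Omega\in L^p$ for all $p<2$ when the boundary is smooth and for all $p<4$ when it is smooth and generic, and that $\cM_\Omega\in L^{2,\infty}$ for every bounded subanalytic set. All these ranges are optimal. As a consequence, for $d\ge2$, Hlawka's lattice point estimate holds without loss for almost every rotation of any such set. The proofs rest on the stationary set method of Basu--Guo--Zhang--Zorin-Kranich, in the weighted form used by Lee and Oh.
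\end{abstract}

\maketitle

\section{Introduction}

Let $d\ge1$, $n=d+1$, and let $\Omega\subset\R^n$ be a \emph{smooth domain}, by which we mean a bounded open set with $C^\infty$ boundary $\cH$. We denote by $\sigma$, $\nu$, and $\kappa$ the surface measure, the outer unit normal, and the Gaussian curvature of $\cH$. If $\kappa$ has no zeros, then
\begin{equation}\label{decay}
|\widehat{\one_\Omega}(\xi)|\le C|\xi|^{-(d+2)/2}.
\end{equation}
This estimate underlies the classical bound of Hlawka \cite{Hl} for the number of lattice points in dilates of $\Omega$. It fails once the curvature vanishes somewhere. For measures on $\cH$ one can restore the decay by inserting a damping factor (\cite{SS,LO}), but in counting problems no such factor is available. Instead, one allows the constant in \eqref{decay} to depend on the direction of $\xi$ and asks how integrable it is.

\subsection{The Randol maximal function}
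For a bounded measurable set $\Omega$, we put
\[
G_\Omega(r,\omega)=r^{(d+2)/2}\,\widehat{\one_\Omega}(r\omega),\qquad
\cM_\Omega(\omega)=\sup_{r>0}|G_\Omega(r,\omega)|.
\]
This maximal function was introduced by Randol, who treated planar domains of finite type in \cite{R1}. In \cite{R2} he showed in all dimensions that
\begin{equation}\label{randol}
\cM_\Omega\in L^p(\Sd)\quad\text{for some } p>2
\end{equation}
if $\Omega$ is convex and $\cH$ is analytic. Svensson \cite{Sv} extended this to smooth convex domains of finite line type. For arbitrary planar convex sets, the bound $\cM_\Omega\in L^{2,\infty}$ is due to Brandolini--Colzani--Iosevich--Podkorytov--Travaglini \cite{BCIPT}.

Less is known without convexity. Colin de Verdi\`ere \cite{CdV} obtained an integrable majorant for generic domains when $n\le7$, using the classification of singularities. Further nonconvex cases were studied by Ikromov \cite{Ik} and Akramova--Ikromov \cite{AI}. For a general smooth domain, integration by parts bounds $\cM_\Omega$ by the Hardy--Littlewood maximal function of the image of $\sigma$ under $\pm\nu$. This loses a square root and gives only $L^{1,\infty}$.

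On the other hand, the estimate $\sup_r\|G_\Omega(r,\cdot)\|_2<\infty$, in which the supremum is taken outside the norm, needs neither convexity nor curvature (Varchenko \cite{V}; see \cite{BHI,IMM} for rough boundaries). However, moving the supremum inside by the Sobolev embedding costs a factor $r^{1/2}$. To the best of our knowledge, it has remained open whether \eqref{randol} holds for nonconvex analytic domains in all dimensions, and whether $\cM_\Omega$ is even integrable for every smooth domain.

\subsection{Main results}
For convex domains of finite type, the Fourier transform is controlled by the volumes of two caps. In the nonconvex case, the height function $x\cdot\omega$ can have arbitrarily complicated critical sets on $\cH$, and no comparable description is available. We avoid analyzing these sets by using the stationary set method of Basu--Guo--Zhang--Zorin-Kranich \cite{BGZZ}. Lee and Oh \cite{LO} applied it to analytic phases with rough definable weights. The point is that the weighted measure of a level strip of the phase, as a function of the level, is monotone on a bounded number of intervals.

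We apply this principle to a signed weight with many vanishing moments. It then bounds an oscillatory integral at one frequency by its own \emph{average over comparable frequencies} (Theorem \ref{ssm}). Thus the supremum over a dyadic range of $r$ costs nothing. A separate argument is used to sum the dyadic ranges.

Near any point, $\cH$ is the graph over its tangent plane of a function $\phi$ with Hessian matrix $\Hs\phi$. Let $W=\ker\Hs\phi(0)$. We call $\cH$ \emph{generic} if, at every point, the linear map $e\mapsto\partial_e\Hs\phi(0)|_{W\times W}$ takes $\R^d$ onto the symmetric bilinear forms on $W$. This says that the second fundamental form is transversal to the manifolds of forms of fixed rank. By Thom's transversality theorem, it holds for a residual set of embeddings.

\begin{thm}\label{main}
Let $d\ge1$ and let $\Omega\subset\R^{d+1}$ be a smooth domain.
\begin{enumerate}
\item[$(a)$] $\cM_\Omega\in L^p(\Sd)$ for all $p<2$.
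\item[$(b)$] If $\kappa$ does not vanish to infinite order at any point, then \eqref{randol} holds. In particular, \eqref{randol} holds whenever $\cH$ is analytic.
\item[$(c)$] If $\cH$ is generic, then $\cM_\Omega\in L^p(\Sd)$ for all $p<4$.
\end{enumerate}
\end{thm}

Since the method does not rely on smoothness, it also gives an endpoint estimate for sets with edges, cusps, and flat faces. The next theorem covers, for example, every bounded set described by finitely many polynomial inequalities.

\begin{thm}\label{sub}
If $\Omega\subset\R^{d+1}$ is bounded and subanalytic, then $\cM_\Omega\in L^{2,\infty}(\Sd)$.
\end{thm}

These results are optimal (see Appendix \ref{app:opt}). There is a smooth domain with $\cM_\Omega\notin L^{2,\infty}$, and no single $p>2$ serves all analytic domains. In $(c)$ we have $\cM_\Omega\notin L^4$ as soon as $\kappa$ has a zero. Finally, $\cM_\Omega\notin L^2$ for a cube. Convex bodies that are neither smooth nor subanalytic are not treated here.

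For an individual smooth domain, the supremum in $r$ has no effect on the critical exponent.

\begin{thm}\label{equiv}
Let $\Omega$ be a smooth domain and $2\le q<\infty$. If $\sup_r\|G_\Omega(r,\cdot)\|_{L^q(\Sd)}$ is finite, then $\cM_\Omega\in L^p(\Sd)$ for all $p<q$.
\end{thm}

\subsection{Application to lattice points}
For $\theta\in SO(n)$, $t\ge1$, and $z\in\R^n$, let
\[
\mathcal D(t,\theta,z)=\#\big(\Z^n\cap(t\theta\Omega+z)\big)-t^n|\Omega|.
\]
Hlawka's estimate is $\mathcal D=O(t^{n-2+2/(n+1)})$ when $\kappa>0$. Rotated domains with vanishing curvature were considered in \cite{R1,R2,CdV,BCIPT}, and Varchenko \cite{V} obtained this bound for smooth domains on average over rotations, for each fixed $t$. We obtain it for all $t$ and $z$ simultaneously.

\begin{cor}\label{lattice}
Let $n\ge3$, and let $\Omega\subset\R^n$ be a smooth domain or a bounded subanalytic set. There is a function $C_\Omega$, which belongs to $L^p(SO(n))$ for all $p<2$, such that
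\[
|\mathcal D(t,\theta,z)|\le C_\Omega(\theta)\,t^{\,n-2+\frac2{n+1}},\qquad t\ge1,\ z\in\R^n .
\]
\end{cor}

\subsubsection*{Organization of the paper}
Section \ref{sec:prelim} reduces the estimates for smooth domains to Proposition \ref{crit}. Section \ref{sec:ssm} contains the version of the stationary set method that we need. Proposition \ref{crit} and Theorem \ref{main} are proved in Section \ref{sec:smooth}, and Theorem \ref{sub} in Section \ref{sec:sub}. Corollary \ref{lattice} and the examples are in the appendices.

\subsection*{Notation}
We use $\widehat f(\xi)=\int e^{-ix\cdot\xi}f(x)dx$ and $\langle\xi\rangle=1+|\xi|$. The ball of radius $r$ about the origin is $B_r$. Constants implicit in $\lesssim$ may depend on $\Omega$ and on the exponents. For $\lambda>0$ we write
\[
G^*_{\Omega,\lambda}(\omega)=\sup_{\lambda\le r\le2\lambda}|G_\Omega(r,\omega)|,\qquad
\|G_\Omega\|_{q,\lambda}^q=\int_\lambda^{2\lambda}\!\!\int_{\Sd}|G_\Omega(r,\omega)|^q\,d\omega\frac{dr}r .
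\]

\section{Preliminary reductions}\label{sec:prelim}

For real functions $\phi$ and $a$ on $\R^d$, we set
\[
F[a](r,v)=r^{d/2}\int e^{-ir(\phi(x)-v\cdot x)}a(x)dx,\qquad r>0,\ v\in\R^d.
\]
For any measurable $\phi$, Plancherel's theorem gives
\begin{equation}\label{planch}
\|F[a](r,\cdot)\|_2=(2\pi)^{d/2}\|a\|_2 .
\end{equation}

\subsection{Reduction to graphs}
Let $\Omega$ be a smooth domain. By the divergence theorem,
\begin{equation}\label{div}
G_\Omega(r,\omega)=ir^{d/2}\int_\cH e^{-ir\omega\cdot x}\,\omega\cdot\nu(x)\,d\sigma(x).
\end{equation}
We expand $\omega\cdot\nu$ in coordinates and use a partition of unity. After rigid motions, this produces finitely many \emph{charts} $(\phi,a)$. Here $a\in C_c^\infty(\R^d)$ is real, and $\phi$ is a graphing function of $\cH$ with $|\nabla\phi|\le1$ near $\supp a$. Note that $|\kappa|\sim|\det\Hs\phi|$.

Write $\omega=(\omega',\omega_n)$ in the coordinates of a chart. If $|\omega_n|\le1/2$, the gradient of $\omega\cdot(x,\phi(x))$ is bounded below, so the integral decays rapidly. Therefore
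\begin{equation}\label{chart}
|G_\Omega(r,\omega)|\lesssim1+\sum_{(\phi,a)}\one_{\{|\omega_n|>1/2\}}\big|F[a](r|\omega_n|,-\omega'/\omega_n)\big|,
\end{equation}
and consequently
\begin{equation}\label{chartq}
\|G_\Omega\|_{q,\lambda}\lesssim1+\sum_{(\phi,a)}\ \sup_{\lambda/2\le r\le2\lambda}\|F[a](r,\cdot)\|_q .
\end{equation}
In the opposite direction we have the following.

\begin{lem}\label{lower}
For $2\le q<\infty$,
\[
\int_{\{\kappa\ne0\}}|\kappa|^{1-q/2}d\sigma\lesssim\liminf_{\lambda\to\infty}\|G_\Omega\|_{q,\lambda}^q .
\]
\end{lem}

\begin{proof}
By Sard's theorem, $\omega$ and $-\omega$ are regular values of $\nu$ for $\omega$ in an open set of full measure. There the solutions $x_j(\omega)$ of $\nu(x)=\pm\omega$ are finite in number and locally smooth in $\omega$. Stationary phase in \eqref{div} gives
\[
G_\Omega(r,\omega)=(2\pi)^{d/2}\sum_jc_je^{-ir\omega\cdot x_j}|\kappa(x_j)|^{-1/2}+O_\omega(r^{-1}),\qquad|c_j|=1 .
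\]
The gradient of $\xi\mapsto\xi\cdot x_j(\xi/|\xi|)$ equals $x_j$. Hence the numbers $\omega\cdot x_j$ are distinct for almost every $\omega$. For such $\omega$, the integral $\int_\lambda^{2\lambda}|G_\Omega|^2dr/r$ tends to $(2\pi)^d(\log2)\sum_j|\kappa(x_j)|^{-1}$. By H\"older's inequality and Fatou's lemma,
\[
\int_{\Sd}\sum_j|\kappa(x_j)|^{-q/2}d\omega\lesssim\liminf_{\lambda\to\infty}\|G_\Omega\|_{q,\lambda}^q .
\]
Since $|\kappa|$ is the Jacobian of $\nu$, the area formula finishes the proof.
\end{proof}

All our results on smooth domains are derived from the next proposition.

\begin{prop}\label{crit}
Let $\Omega$ be a smooth domain and $2\le q<\infty$. Suppose that
\begin{align}
\label{h1}
\|G_\Omega\|_{q,\lambda}&\le C_\epsilon\lambda^\epsilon&&\text{for all }\lambda\ge2,\ \epsilon>0,\\
\label{h2}
\int_{\{\kappa\ne0\}}|\kappa|^{1-p/2}d\sigma&<\infty&&\text{for all }1\le p<q.
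\end{align}
Then $\cM_\Omega\in L^p(\Sd)$ for all $p<q$.
\end{prop}

If $\|G_\Omega\|_{q,\lambda}$ is bounded in $\lambda$, then \eqref{h2} follows from Lemma \ref{lower}. So Proposition \ref{crit} implies Theorem \ref{equiv}. By \eqref{planch} and \eqref{chartq}, it also implies Theorem \ref{main}$(a)$.

\subsection{Phases of constant rank}
We need standard stationary phase estimates, with constants that depend polynomially on the data.

\begin{lem}\label{sp}
There are $m$ and $C_0$, depending only on $d$, with the following property. Let $A\ge2$, $0\le k\le d$, and $\gamma=(d-k)/2$. Let $a\in C_c^\infty(B_A)$, and let $\phi$ be smooth on the $A^{-1}$-neighborhood $V$ of $\supp a$. Suppose that the derivatives of $a$ and $\phi$ of order at most $m$ are bounded by $A$ on $V$. Suppose also that, at each point of $V$, $\Hs\phi$ has exactly $k$ nonzero eigenvalues, all of modulus at least $A^{-1}$. Then, for $r\ge1$,
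\begin{equation}\label{sp1}
\|F[a](r,\cdot)\|_\infty\le A^{C_0}r^{\gamma},\qquad\|F[a](r,\cdot)\|_1\le A^{C_0}r^{-\gamma}.
\end{equation}
If $k=d$, we also have
\begin{equation}\label{sp2}
|F[a](r,v)|\le(2\pi)^{d/2}\sum_{\nabla\phi(x)=v}|a(x)||\det\Hs\phi(x)|^{-1/2}+A^{C_0}r^{-1}.
\end{equation}
\end{lem}

\begin{proof}
Let $J(r,\eta)=\int e^{-i(r\phi(x)-\eta\cdot x)}a(x)dx$. We first consider the normalized case. Here $\supp a\subset B_1$, $\|a\|_{C^m}\le1$, $\Hs\phi$ has rank $k$ on $B_{10}$, and $\phi$ is sufficiently close to $\frac12\sum_{i\le k}\pm x_i^2$ in $C^m(B_{10})$. We claim that, for all $r>0$,
\begin{equation}\label{model}
\|J(r,\cdot)\|_\infty\lesssim\langle r\rangle^{-k/2},\qquad\|J(r,\cdot)\|_1\lesssim\langle r\rangle^{k/2}.
\end{equation}
If $r\le1$ or $|\eta|\ge2r$, integration by parts gives $|J|\lesssim\langle\eta\rangle^{-d-1}$, which is acceptable. So let $r\ge1$ and $\eta=rv$ with $|v|<2$.

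Write $x=(x',x'')\in\R^k\times\R^{d-k}$. For $|x''|\le1$, the function $x'\mapsto\phi(x)-v'\cdot x'$ has a unique critical point in $|x'|\le5$. Let $\Psi(v',x'')$ be the critical value. Stationary phase with parameters (\cite[Corollary 1.1.8]{So}) gives
\[
J(r,rv)=r^{-k/2}\int e^{-ir(\Psi(v',x'')-v''\cdot x'')}b(r,v',x'')dx''.
\]
Here $b$ is supported in $|x''|\le1$, and its $x''$-derivatives up to order $d+1$ are bounded if $m$ is large. The matrix $\partial_{x''}^2\Psi$ is the Schur complement of $\partial^2_{x'}\phi$ in $\Hs\phi$. It vanishes because $\Hs\phi$ has rank $k$. Thus $\Psi=\Psi_0(v')+\Theta(v')\cdot x''$, and
\[
|J(r,rv)|\lesssim r^{-k/2}(1+r|v''-\Theta(v')|)^{-d-1}.
\]
This proves \eqref{model}. When $k=d$, the usual asymptotic formula also gives, for all $r>0$,
\begin{equation}\label{model2}
|J(r,rv)|\le(2\pi/r)^{d/2}\sum_{\nabla\phi(x)=v}|a(x)||\det\Hs\phi(x)|^{-1/2}+Cr^{-d/2-1}.
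\end{equation}

In general, let $\rho=A^{-C_1}$ with $C_1$ large. By a nonnegative partition of unity, we split $a$ into $A^{O(1)}$ pieces supported in balls of radius $c\rho A^{-1/2}$ with centers $x_0\in\supp a$. Choose a matrix $L$ with $\|L^{\pm1}\|\lesssim A^{1/2}$ such that $L^t\Hs\phi(x_0)L=\operatorname{diag}(\pm1,\dots,\pm1,0,\dots,0)$. The substitution $x=x_0+\rho Ly$ leads to the frequency $r\rho^2$ and the phase
\[
\rho^{-2}\big(\phi(x_0+\rho Ly)-\phi(x_0)-\rho\nabla\phi(x_0)\cdot Ly\big).
\]
Its derivatives of order $3\le j\le m$ are $O(\rho^{j-2}A^{1+j/2})$, so it is normalized. The new amplitude has $C^m$ norm $A^{O(1)}$. The substitution preserves the leading term in \eqref{model2} and changes all other bounds by factors $A^{O(1)}$. We sum the pieces and use $F[a](r,v)=r^{d/2}J(r,rv)$ to obtain \eqref{sp1} and \eqref{sp2}.
\end{proof}

\section{Stationary set method with cancellation}\label{sec:ssm}

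\subsection{Definable functions}
Unless another structure is named, \emph{definable} means definable in $\R_{an}$, the real field with restricted analytic functions. Semialgebraic sets and bounded subanalytic sets are definable. Definability is preserved by sums, products, compositions, derivatives, suprema, and distance functions. We use the following facts.

\begin{enumerate}
\item[(D1)] A definable set is a finite disjoint union of analytic cells, and its boundary has measure zero. A definable function $h:(0,1)\to\R$ satisfies $|h(t)|\le t^{-C}$ for some $C$ and all small $t$. See \cite{DM}.
\item[(D2)] If $f(x,y)$ is definable and $f(\cdot,y)$ is integrable for each $y$, then $\int f(x,y)dx$ is definable in $\R_{an,\exp}$ (Cluckers--Miller \cite{CM}). The structure $\R_{an,\exp}$ is $o$-minimal (\cite{DMM}).
\item[(D3)] In an $o$-minimal expansion of $\R$, the fibers of a definable set have a uniformly bounded number of connected components. If $h(\beta,y)$ is definable in such an expansion, there is an $L$, independent of $y$, such that $\R$ is a union of at most $L$ points and intervals on each of which $h(\cdot,y)$ is monotone. See \cite{DM} and \cite[Section 2]{BGZZ}.
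\end{enumerate}

\begin{lem}\label{tube}
If $E$ is a bounded definable set, then $|\{x:\dist(x,\partial E)<t\}|\lesssim t$ for $0<t\le1$.
\end{lem}

\begin{proof}
The Lipschitz function $h=\min(\dist(\cdot,\partial E),t)$ satisfies $|\nabla h|=1$ almost everywhere on this set, and it is constant outside a fixed ball. By (D3), its variation on each line is $O(t)$. Hence $\int|\nabla h|\lesssim t$.
\end{proof}

\subsection{A bound by averages in the frequency}
In \cite{BGZZ,LO}, (D2) and (D3) are used to bound an oscillatory integral by the mass of a level strip of the phase. It is classical that, conversely, this mass is bounded by an average of the oscillatory integral over frequencies (see \cite{CCW}). That average includes the low frequencies, which are too large for our purpose. We suppress them by replacing the indicator function of the strip with a spline that has vanishing moments.

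\begin{thm}\label{ssm}
Let $\Phi(x,y)$ and $a(x,y)$ be real definable functions, with $a(\cdot,y)$ integrable for every $y$. Set $I(r,y)=\int e^{-ir\Phi(x,y)}a(x,y)dx$. For each integer $N\ge1$, there is a constant $C$, independent of $r>0$ and $y$, such that
\[
|I(r,y)|\le C\int_0^\infty|I(rs,y)|\min(s,s^{-1})^N\frac{ds}s .
\]
\end{thm}

\begin{proof}
Let $\psi$ be the derivative of order $N+1$ of the $(2N+4)$-fold convolution power of $\one_{[-1,1]}$. Then $\psi$ is a compactly supported, piecewise polynomial $C^1$ function, and
\[
\widehat\psi(s)=(is)^{N+1}(2s^{-1}\sin s)^{2N+4}.
\]
In particular, $\widehat\psi(1)\ne0$. We consider
\[
S(\beta)=S(\beta,r,y)=\int\psi(\beta-r\Phi(x,y))\,a(x,y)dx .
\]
The functions $S$ and $S'$ are continuous and integrable in $\beta$, and $\widehat S(s)=\widehat\psi(s)I(rs,y)$. By (D2) and (D3), $S$ is piecewise monotone with at most $L$ pieces, where $L$ does not depend on $(r,y)$. Using this and Fourier inversion, we get
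\[
|\widehat\psi(1)I(r,y)|=|\widehat{S'}(1)|\le\int|S'|\le2L\sup|S|\le\frac L\pi\int_\R|\widehat\psi(s)||I(rs,y)|ds .
\]
Since $|I(-t,y)|=|I(t,y)|$, the theorem follows from the formula for $\widehat\psi$.
\end{proof}

Taking $\Phi=x\cdot\omega$, $a=\one_\Omega$, and $N=d+2$, we obtain
\begin{equation}\label{rh}
|G_\Omega(r,\omega)|\le C\int_0^\infty|G_\Omega(rs,\omega)|\min(s,s^{-1})\frac{ds}s
\end{equation}
for every bounded definable set $\Omega$. The constant is uniform when $\Omega$ varies in a definable family.

\section{Proofs of Proposition \ref{crit} and Theorem \ref{main}}\label{sec:smooth}

\subsection{A single dyadic range}
A smooth domain need not be definable. However, on small cubes it is very close to a semialgebraic set of bounded complexity.

\begin{lem}\label{dyadic}
If \eqref{h1} holds, then $\|G^*_{\Omega,\lambda}\|_q\le C_\epsilon\lambda^\epsilon$ for all $\lambda\ge2$ and $\epsilon>0$.
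\end{lem}

\begin{proof}
Let $0<\epsilon<1/2$, $\alpha=(n+1)/2-\epsilon$, and $s=\alpha-n/q$, so that $0<s\le n$. Summing \eqref{h1} over dyadic shells gives $\langle\xi\rangle^s\widehat{\one_\Omega}\in L^q(\R^n)$.

Write $\Omega=\{\varrho<0\}$, where $\varrho$ is smooth, equals a positive constant outside a compact set, and has nonzero gradient on $\{\varrho=0\}$. Then $|\{|\varrho|\le t\}|\lesssim t$ for small $t$. Let $\zeta$ be the $(n+2)$-fold convolution power of $\one_{[0,1]^n}$. We set $\delta=\lambda^{-\epsilon}$ and $\zeta_k=\zeta(\delta^{-1}\cdot-k)$ for $k\in\Z^n$. These functions form a partition of unity, and $O(\delta^{-n})$ of the functions $u_k=\zeta_k\one_\Omega$ are nonzero. By Young's inequality,
\begin{equation}\label{young}
\|\langle\xi\rangle^s\widehat{u_k}\|_q\lesssim\|\langle\xi\rangle^s\widehat{\zeta_k}\|_1\|\langle\xi\rangle^s\widehat{\one_\Omega}\|_q\lesssim\delta^{-n}.
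\end{equation}

Fix an integer $D\ge n/\epsilon$. Let $P_k$ be the Taylor polynomial of $\varrho$ of degree $D$ at $\delta k$, and put $\tilde u_k=\zeta_k\one_{\{P_k<0\}}$. Since $|\varrho-P_k|\lesssim\delta^D$ on $\supp\zeta_k$, we have $\|u_k-\tilde u_k\|_1\lesssim\lambda^{-n}$. All the $\tilde u_k$ belong to one semialgebraic family, whose parameters are $\delta$, $k\in\R^n$, and the coefficients of the polynomial. We apply Theorem \ref{ssm} to this family with $N=n$, and then replace $\tilde u_k$ by $u_k$ on both sides. For $\lambda\le r\le2\lambda$, this and H\"older's inequality give
\begin{align*}
|\widehat{u_k}(r\omega)|&\lesssim\lambda^{-n}+\int_0^\infty|\widehat{u_k}(t\omega)|\min(t/\lambda,\lambda/t)^n\frac{dt}t\\
&\lesssim\lambda^{-n}+\lambda^{-\alpha}\Big(\int_0^\infty|\widehat{u_k}(t\omega)|^qt^{sq+n}\frac{dt}t\Big)^{1/q}.
\end{align*}
By \eqref{young}, the last expression has $L^q(\Sd)$ norm $O(\lambda^{-\alpha}\delta^{-n})$. Summing over $k$, we get $\|G^*_{\Omega,\lambda}\|_q\lesssim\lambda^{(2n+1)\epsilon}$.
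\end{proof}

\subsection{Decomposition by the size of the curvature}
We now show that Lemma \ref{dyadic} is needed only on a small set of directions. Fix a chart $(\phi,a)$, and let $K=\supp a$ and $\Delta=\det\Hs\phi$. For small $t>0$, let $E_t$ be the $t^2$-neighborhood of $\nabla\phi(Z_t)$, where $Z_t=\{x\in K:|\Delta(x)|\le2t\}$. We also set
\[
N(v)=\#\{x\in K:\nabla\phi(x)=v\},\qquad
\mathcal K(v)=\sum_{x\in K:\,\nabla\phi(x)=v}|\Delta(x)|^{-1/2}.
\]
The next lemma is a simple case of Yomdin's quantitative Sard theory (see \cite{YC}).

\begin{lem}\label{sard}
We have $|E_t|\lesssim t^{1/d}$, and $N\in L^p(\R^d)$ for every $p<\infty$.
\end{lem}

\begin{proof}
Cover $Z_t$ by $O(t^{-d})$ balls of radius $t$ with centers in $Z_t$. At each center, $\Hs\phi$ has an eigenvalue of size $O(t^{1/d})$. So the $t^2$-neighborhood of the image of the ball under $\nabla\phi$ lies in a box with $d-1$ sides $O(t)$ and one side $O(t^{1+1/d})$. This proves the first assertion.

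Let $0<\epsilon<1$, let $t$ be small depending on $\epsilon$, and let $v\notin E_t$. Every solution $x\in K$ of $\nabla\phi(x)=v$ satisfies $\|\Hs\phi(x)^{-1}\|\lesssim t^{-1}$. Hence these solutions are $ct$-separated for a small $c>0$. Cover $K$ by $O(t^{-d\epsilon})$ balls of radius $t^\epsilon$. On the double of each ball, $\phi$ is within $O(t^3)$ in $C^2$ of a Taylor polynomial $P$ of degree $D=D(\epsilon)$. If $x$ is a solution in the ball, the map
\[
y\mapsto y-\Hs\phi(x)^{-1}(\nabla P(y)-v)
\]
has derivative of norm at most $1/2$ for $|y-x|\le ct/3$, and it moves $x$ by $O(t^2)$. Its fixed point is a nondegenerate solution of $\nabla P=v$, and different $x$ give different fixed points. By B\'ezout's theorem there are at most $D^d$ of them. Thus $N\le C_\epsilon t^{-d\epsilon}$ outside $E_t$. Since $\epsilon$ is arbitrary and $N$ has bounded support, the second assertion follows from the first.
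\end{proof}

\begin{lem}\label{good}
There is a constant $C_2$ such that $|F[a](r,v)|\lesssim1+\mathcal K(v)$ whenever $t$ is small, $v\notin E_t$, and $r\ge t^{-C_2}$.
\end{lem}

\begin{proof}
Fix $\chi\in C_c^\infty((-2,2))$ with $0\le\chi\le1$ and $\chi=1$ on $[-1,1]$. Write $a=b+b'$ with $b=a\chi(\Delta/t)$. On $\supp b$ we have $|\nabla\phi-v|\ge t^2$ and $|\partial^\alpha b|\lesssim t^{-|\alpha|}$. Integrating by parts $d$ times, we get $|F[b]|\lesssim r^{d/2}(rt^4)^{-d}\le1$ if $C_2\ge8$. To $b'$ we apply \eqref{sp2} with $A=Ct^{-m}$. The error term is bounded if $C_2\ge mC_0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{crit}]
Let $1\le p<p_1<q$. In each chart,
\[
\mathcal K(v)\le N(v)\Big(\sum_{x\in K:\,\nabla\phi(x)=v}|\Delta(x)|^{-p_1/2}\Big)^{1/p_1}.
\]
The second factor is in $L^{p_1}$ by Sard's theorem, the area formula, and \eqref{h2}. Hence $\mathcal K\in L^p$ by Lemma \ref{sard} and H\"older's inequality.

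For large dyadic $\lambda$, we use Lemma \ref{good} with $t=(\lambda/2)^{-1/C_2}$. By \eqref{chart}, there are a function $\mathcal K_\Omega\in L^p(\Sd)$, a number $c>0$, and sets $\mathcal E_\lambda\subset\Sd$ with $|\mathcal E_\lambda|\lesssim\lambda^{-c}$, such that $G^*_{\Omega,\lambda}\le\mathcal K_\Omega$ outside $\mathcal E_\lambda$. Since $G_\Omega$ is bounded for bounded $r$,
\[
\cM_\Omega\le C+\mathcal K_\Omega+\sum_\lambda G^*_{\Omega,\lambda}\one_{\mathcal E_\lambda}.
\]
By Lemma \ref{dyadic}, the terms of the series have $L^p$ norm $O(\lambda^{\epsilon-c(1/p-1/q)})$. They are summable when $\epsilon$ is small.
\end{proof}

\subsection{Proof of Theorem \ref{main}$(b)$}
If $\cH$ is analytic, then $\kappa\ne0$ at a point of each component farthest from the origin. So $\kappa$ vanishes nowhere to infinite order. Under the latter assumption, the sublevel set estimate (see \cite{CCW}) gives $|Z_t|\lesssim t^c$ in each chart, for some $c>0$.

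Following Sogge--Stein \cite{SS}, we decompose according to the size of the curvature. Put $a_0=a(1-\chi(2\Delta))$ and $a_j=a(\chi(2^j\Delta)-\chi(2^{j+1}\Delta))$ for $j\ge1$. Then $a=\sum_ja_j$ almost everywhere. By \eqref{planch} and by \eqref{sp1} with $k=d$,
\[
\|F[a_j](r,\cdot)\|_2\lesssim2^{-cj/2},\qquad\|F[a_j](r,\cdot)\|_\infty\lesssim2^{Cj},\qquad r\ge1.
\]
Hence the $L^q$ norms are summable in $j$, uniformly in $r$, if $q>2$ is close to $2$. By \eqref{chartq}, $\|G_\Omega\|_{q,\lambda}$ is bounded. Lemma \ref{lower} and Proposition \ref{crit} now give \eqref{randol}. \qed

\subsection{Proof of Theorem \ref{main}$(c)$}\label{sec:gen}
By compactness, it suffices to consider charts in which $\phi$ is the graphing function over a tangent plane and $a$ is supported in a sufficiently small neighborhood of $0$. We may assume that $\ker\Hs\phi(0)=\{0\}\times\R^l\subset\R^{d-l}\times\R^l$. By Plancherel's theorem,
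\[
\|F[a](r,\cdot)\|_4^4=(2\pi r)^d\iiint e^{-ir\,y\cdot Bz}a(x)a(x+y)a(x+z)a(x+y+z)\,dxdydz,
\]
where $B=B(x,y,z)=\int_0^1\!\int_0^1\Hs\phi(x+sy+tz)\,dsdt$. We write this symmetric matrix in blocks $B_{ij}$, write $y=(y',y'')$ and $z=(z',z'')$ accordingly, and set
\[
Y=y'+B_{11}^{-1}B_{12}y'',\qquad Z=B_{11}z'+B_{12}z'',\qquad S=B_{22}-B_{21}B_{11}^{-1}B_{12}.
\]
Then $y\cdot Bz=Y\cdot Z+y''\cdot Sz''$.

At the origin, $B_{11}$ is invertible and $B_{12}=0$. So $d_xS=d_xB_{22}$ there, and this maps onto the symmetric $l\times l$ matrices because $\cH$ is generic. Also $d_xY=d_xZ=0$ at the origin. Hence, for a suitable linear function $u$ of $x$, the variables $(S,u,Y,y'',Z,z'')$ are local coordinates near the origin of $\R^{3d}$.

In these coordinates the phase is linear in $Z$ and $S$, with gradients of size $|Y|$ and $\sim|y''||z''|$, respectively. Integrating by parts in $Z$ and $S$, we obtain for $r\ge1$
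\[
\|F[a](r,\cdot)\|_4^4\lesssim r^d\int_{|Y|,|y''|,|z''|\le C}\frac{dY\,dy''\,dz''}{(1+r|Y|)^{d+1}(1+r|y''||z''|)^{d+1}}\lesssim\log(2+r).
\]
By \eqref{chartq}, \eqref{h1} holds with $q=4$.

For $y=z=0$ we have $\Delta=\det B_{11}\det S$, and $x\mapsto S$ is a submersion. Using the eigenvalues as coordinates, one sees that $|\det S|^{-s}$ is locally integrable on symmetric matrices for $s<1$. So \eqref{h2} holds with $q=4$, and Proposition \ref{crit} applies. \qed

\section{Proof of Theorem \ref{sub}}\label{sec:sub}

By \eqref{rh}, we have
\[
\cM_\Omega(\omega)\lesssim\sup_{\lambda>0}\int_\lambda^{2\lambda}|G_\Omega(r,\omega)|\frac{dr}r .
\]
Since $\cM_\Omega$ is even and we may permute the coordinates, it suffices to work on the set $\{\omega_n\ge n^{-1/2}\}$. There $v=-\omega'/\omega_n$ satisfies $|v|\le d$.

By (D1), up to a null set $\Omega$ is a finite disjoint union of cells
\[
\{(x,x_n):x\in U,\ \phi_1(x)<x_n<\phi_2(x)\},
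\]
where $U\subset\R^d$ is a bounded, connected, open definable set and $\phi_1,\phi_2$ are analytic and definable. The Fourier transform of such a cell at $r\omega$ equals
\begin{equation}\label{cell}
\frac1{ir\omega_n}\int_U\big(e^{-ir\omega_n(\phi_1(x)-v\cdot x)}-e^{-ir\omega_n(\phi_2(x)-v\cdot x)}\big)dx .
\end{equation}
Let $\phi$ be one of these functions. Since $F[\one_U]$ is bounded for $r\le1$, it is enough to show that $\mathcal N[\one_U]\in L^{2,\infty}(B_d)$, where
\[
\mathcal N[a](v)=\sup_{\lambda=1,2,4,\dots}\ \int_\lambda^{2\lambda}|F[a](r,v)|\frac{dr}r .
\]

\subsection{Decomposition away from the singular set}
We replace $U$ by the open definable subset of full measure on which $\Hs\phi$ has its maximal rank $k$. Let $\rho(x)=\dist(x,\R^d\setminus U)$. On the compact set $\{\rho\ge t\}$, the derivatives of $\phi$ up to order $m$ and the reciprocals of the nonzero eigenvalues of $\Hs\phi$ are bounded. The best bound is a definable function of $t$, so it is at most $Ct^{-C}$ for $t\le1$ by (D1).

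For $j\ge0$, let $\vartheta_j$ be the convolution of $\one_{\{\rho\ge2^{-j}\}}$ with a standard mollifier supported in $B_{2^{-j-1}}$. Set $a_0=\vartheta_0$ and $a_j=\vartheta_j-\vartheta_{j-1}$. Then $\one_U=\sum_ja_j$, and $\supp a_j\subset\{2^{-j-1}\le\rho\le2^{-j+2}\}$ for $j\ge1$. By Lemma \ref{tube},
\[
\|a_j\|_2^2\le\|a_j\|_1\lesssim2^{-j}.
\]
Moreover, Lemma \ref{sp} applies to $a_j$ with $A=C2^{Cj}$. Since $L^{2,\infty}$ is normable, the theorem follows once we prove
\begin{equation}\label{goal}
\|\mathcal N[a_j]\|_{L^{2,\infty}(B_d)}^2\lesssim(1+j)2^{-j}.
\end{equation}

Fix $j$ and write $f_\lambda=\int_\lambda^{2\lambda}|F[a_j](r,\cdot)|dr/r$. By \eqref{planch} and \eqref{sp1}, with $D=C2^{Cj}$ for a larger $C$ and $\gamma=(d-k)/2$,
\begin{equation}\label{three}
\|f_\lambda\|_\infty\le D\lambda^\gamma,\qquad\|f_\lambda\|_2^2\lesssim2^{-j},\qquad\|f_\lambda\|_1\le D\lambda^{-\gamma}.
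\end{equation}

\subsection{Proof of \eqref{goal} for $k<d$}
In this case $\gamma\ge1/2$. Let $\alpha>0$. If $\lambda^\gamma\le\alpha/D$, the set $\{f_\lambda>\alpha\}$ is empty. The $L^1$ bound in \eqref{three} gives
\[
\sum_{\lambda^\gamma\ge2^jD\alpha}|\{f_\lambda>\alpha\}|\le\sum_{\lambda^\gamma\ge2^jD\alpha}\alpha^{-1}D\lambda^{-\gamma}\lesssim2^{-j}\alpha^{-2}.
\]
The number of remaining dyadic $\lambda$ is $O(1+j)$, independently of $\alpha$. For each of them, the $L^2$ bound gives $|\{f_\lambda>\alpha\}|\lesssim2^{-j}\alpha^{-2}$. This proves \eqref{goal}.

\subsection{Proof of \eqref{goal} for $k=d$}
There are $O(1+j)$ dyadic numbers $1\le\lambda\le2^jD$, and for these we use the $L^2$ bound. For all other $\lambda$, \eqref{sp2} gives
\[
f_\lambda(v)\lesssim2^{-j}+\sum_{x\in U:\,\nabla\phi(x)=v}|a_j(x)||\det\Hs\phi(x)|^{-1/2}.
\]
The right-hand side does not depend on $\lambda$. The fibers of $\nabla\phi$ in $U$ are discrete, so the number of terms is bounded by (D3). By the Cauchy--Schwarz inequality and the area formula, the sum has $L^2$ norm $O(\|a_j\|_2)$. Hence \eqref{goal} holds, and the proof of Theorem \ref{sub} is complete. \qed

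\appendix

\section{Proof of Corollary \ref{lattice}}

Fix $1<p<2$. In this appendix the measures on $\Sd$ and $SO(n)$ are normalized. For dyadic $K\ge1$, let $\Lambda_K=\{k\in\Z^n:K\le|k|<2K\}$ and
\[
\mathcal A_Kg(\theta)=\frac1{\#\Lambda_K}\sum_{k\in\Lambda_K}g(\theta^{-1}k/|k|)-\int_{\Sd}g .
\]

\begin{lem}\label{gap}
If $n\ge3$, then $\|\mathcal A_Kg\|_p\lesssim K^{-\eta}\|g\|_p$ for some $0<\eta\le1/10$.
\end{lem}

\begin{proof}
The $L^1$ operator norm is at most $2$, so by interpolation it suffices to treat $L^2$. Let $g=\sum g_l$ be the expansion in spherical harmonics, and let $P_l$ be the corresponding Gegenbauer polynomial with $P_l(1)=1$. By the Funk--Hecke formula,
\[
\|\mathcal A_Kg\|_2^2=\sum_{l\ge1}m_l\|g_l\|_2^2,\qquad
m_l=\frac1{(\#\Lambda_K)^2}\sum_{k,k'\in\Lambda_K}P_l\Big(\frac{k\cdot k'}{|k||k'|}\Big).
\]
For a unit vector $u'$, the function $u\mapsto P_l(u\cdot u')$ has mean zero, is bounded by $1$, and has Lipschitz constant $O(l)$. Comparing the sum in $k$ with an integral gives $|m_l|\lesssim l/K$.

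Since $n\ge3$, we also have $|P_l(\cos\vartheta)|\lesssim(l\sin\vartheta)^{-1/2}$ (\cite[Theorem 7.32.2]{Sz}). The proportion of $k$ whose angle $\vartheta$ with $k'$ satisfies $\sin\vartheta\le l^{-1/2}$ is $O(l^{-1/2}+K^{-1})$. So $|m_l|\lesssim l^{-1/4}+K^{-1}$. Together, the two bounds give $|m_l|\lesssim K^{-1/5}$.
\end{proof}

Let $\varrho=\dist(\cdot,\Omega)-\dist(\cdot,\R^n\setminus\Omega)$ and $\Omega_s=\{\varrho<s\}$. For small $s>0$ we have $|\Omega_s\setminus\Omega_{-s}|\lesssim s$. In the subanalytic case this is Lemma \ref{tube}. We claim that
\begin{equation}\label{unif}
\|G^*_{\Omega_s,\lambda}\|_p\lesssim1\quad\text{uniformly in }\lambda\ge1\text{ and small }|s|.
\end{equation}
If $\Omega$ is smooth, the domains $\Omega_s$ have defining functions and charts with uniform bounds. The constants in the proof of Theorem \ref{main}$(a)$ depend only on such bounds, so \eqref{unif} holds. If $\Omega$ is subanalytic, the sets $\Omega_s$ form a definable family. By (D3), each of them meets every line in a bounded number of intervals. Integrating along coordinate lines as in \eqref{cell} and using \eqref{planch}, we get $\|G_{\Omega_s}\|_{2,\mu}\lesssim1$ for all $\mu>0$. Then \eqref{unif} follows from \eqref{rh}.

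We now use the smoothing argument of \cite{Hl}. Let $T$ be a large dyadic number, $T\le t\le2T$, $\varepsilon=T^{-d/(d+2)}$, and $s=3\varepsilon/T$. If $\varphi_\varepsilon$ is a standard radial mollifier supported in $B_\varepsilon$, then
\[
\one_{t\Omega_{-s}}*\varphi_\varepsilon\le\one_{t\Omega}\le\one_{t\Omega_s}*\varphi_\varepsilon .
\]
Let $g_{T,K}(\omega)$ be the supremum of $|G_{\Omega_s}(r,\omega)|+|G_{\Omega_{-s}}(r,\omega)|$ over $2\pi TK\le r\le8\pi TK$. By \eqref{unif}, $\|g_{T,K}\|_p\lesssim1$. The Poisson summation formula gives
\[
|\mathcal D(t,\theta,z)|\lesssim T^d\varepsilon+\sum_K(TK)^{d/2}(1+\varepsilon K)^{-n}\big(1+|\mathcal A_Kg_{T,K}(\theta)|\big).
\]
Since $T^d\varepsilon=(T/\varepsilon)^{d/2}=T^{n-2+2/(n+1)}$, the right-hand side is at most a constant times $T^{n-2+2/(n+1)}(1+R_T(\theta))$, where
\[
R_T=\sum_K(\varepsilon K)^{d/2}(1+\varepsilon K)^{-n}|\mathcal A_Kg_{T,K}| .
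\]
By Lemma \ref{gap}, $\|R_T\|_p\lesssim\varepsilon^\eta$, which is summable over dyadic $T$. For bounded $t$ the estimate is trivial. So we may take $C_\Omega=C(1+\sum_TR_T)$. \qed

\section{Optimality of the exponents}\label{app:opt}

\subsection{Theorem \ref{sub} and Theorem \ref{main}$(b)$}
Let $h(\omega)=\sup_{x\in\Omega}x\cdot\omega$. Choose a real $\psi\in C_c^\infty(\R)$ whose moments of order at most $d$ vanish, with $\psi\ge\one_{[0,1]}$ on $[0,\infty)$. Integrating $\psi((h(\omega)-x\cdot\omega)/\delta)$ over $\Omega$, we get
\[
|\{x\in\Omega:x\cdot\omega\ge h(\omega)-\delta\}|\le\int|\widehat\psi(s)||\widehat{\one_\Omega}(s\omega/\delta)|ds\lesssim\delta^{(d+2)/2}\cM_\Omega(\omega).
\]
For the unit cube and $\delta=C|\omega-e_n|$ small, the left-hand side is $\gtrsim\delta$. Thus $\cM_\Omega(\omega)\gtrsim|\omega-e_n|^{-d/2}$ near $e_n$, and $\cM_\Omega\notin L^2$.

Next let $\Omega=\{|x'|^{2m}+x_n^{2m}<1\}$ with $m\ge2$, and let $|\omega-e_n|=\tau^{2m-1}$ be small. For $\delta=C\tau^{2m}$, the cap contains the set $\{|x'|\le\tau,\ \tau^{2m}<1-x_n<2\tau^{2m}\}$. Hence $\cM_\Omega(\omega)\gtrsim\tau^{-d(m-1)}$, and $\cM_\Omega\notin L^p$ for $p\ge2+1/(m-1)$.

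\subsection{Theorem \ref{main}$(c)$}
Near a zero of $\kappa$, we saw in Section \ref{sec:gen} that $|\kappa|\sim|\det S|$, where $S$ is a submersion vanishing at that point. The function $|\det S|^{-1}$ is not integrable near the zero matrix. So Lemma \ref{lower} with $q=4$ shows that $\cM_\Omega\notin L^4$.

\subsection{Theorem \ref{main}$(a)$}
Let $\Omega^0\subset\{x_n<0\}$ be a smooth domain whose boundary contains $[-1,2]^d\times\{0\}$. For smooth $\phi\ge0$ supported in $[0,1]^d$, the set $\Omega^1=\Omega^0\cup\{0\le x_n<\phi(x')\}$ is also a smooth domain, and
\begin{equation}\label{diff}
i\xi_n\big(\widehat{\one_{\Omega^1}}-\widehat{\one_{\Omega^0}}\big)(\xi)=\int e^{-i\xi'\cdot x}\big(1-e^{-i\xi_n\phi(x)}\big)dx .
\end{equation}
Fix disjoint open cubes $Q_j\subset[0,1]^d$, $j\ge1$. We choose $N_j$, $\phi_j$, and $R_j$ inductively, writing
\[
U_j=\{x\in Q_j:\cos(N_jx_1)>1/2\},\qquad D_j=\{\xi':|\xi'-N_je_1|\le1/(4d)\}.
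\]

First take $N_j\ge j|Q_j|^{-2}$ so large that $|U_j|\ge|Q_j|/4$ and $\sum_{i<j}|\widehat{\one_{U_i}}|\le|Q_j|/100$ on $D_j$. Note that $\operatorname{Re}\widehat{\one_{U_j}}\ge|Q_j|/16$ on $D_j$.

The set $U_j$ is a finite union of disjoint open boxes. So there is a smooth $\phi_j\ge0$ with $\{\phi_j>0\}=U_j$ and $\nabla\phi_j\ne0$ almost everywhere on $U_j$. We scale it so that $\|\phi_j\|_{C^j}\le2^{-j}$ and $R_i\|\phi_j\|_\infty\le|Q_i|/200$ for all $i<j$.

Finally, by the Riemann--Lebesgue lemma, we can choose $R_j\ge N_j$ such that
\[
\sum_{l\le j}\Big|\int_{U_l}e^{-i(\xi'\cdot x+\xi_n\phi_l(x))}dx\Big|\le\frac{|Q_j|}{100},\qquad\xi'\in D_j,\ \xi_n\ge R_j .
\]

Let $\phi=\sum_j\phi_j$. On $D_j\times[R_j,2R_j]$, the integral in \eqref{diff} has modulus at least $(\frac1{16}-\frac3{100})|Q_j|$. The directions of these frequencies form a set of measure $\gtrsim N_jR_j^{-d}$, on which $\cM_{\Omega^0}+\cM_{\Omega^1}\gtrsim R_j^{d/2}|Q_j|$. Therefore
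\[
\|\cM_{\Omega^0}+\cM_{\Omega^1}\|^2_{L^{2,\infty}}\gtrsim N_j|Q_j|^2\ge j
\]
for every $j$. Hence at least one of the two maximal functions is not in $L^{2,\infty}$.

\end{document}
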